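\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bl}{{\boldsymbol{\lambda}}}
\newcommand{\bs}{{\boldsymbol{\sigma}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Independence of Full Cycle Types]{Asymptotic Independence of Full Cycle Types for Random Permutations from Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
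Let $\Gamma$ be the fundamental group of a closed hyperbolic surface, or a free group, and let $\phi\in\Hom(\Gamma,S_n)$ be uniformly random. Fix non-powers $\gamma_1,\dots,\gamma_t\in\Gamma$, no one of which is conjugate to another or to the inverse of another. For orientable surfaces, Maoz proved that the numbers of cycles of bounded length in $\phi(\gamma_1),\dots,\phi(\gamma_t)$ are asymptotically independent.

We remove the bound on the length. The joint law of the full cycle types is within total variation distance $O(1/n)$ of that of independent uniform permutations, conditioned on the sign relations forced by homology. The rate is optimal. We also extend Maoz's factorization of moments to the optimal range of growing exponents, and prove a local limit theorem. In particular, the long cycles follow independent Poisson--Dirichlet laws, and every non-power word is almost uniform on the alternating groups.
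\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed connected hyperbolic surface and let $\Gamma=\pi_1(X)$. When $X$ is orientable of genus $g\geq2$,
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle .
\]
A uniformly random $\phi\in\Hom(\Gamma,S_n)$ is the monodromy of a random $n$-sheeted cover of $X$. We write $\Prob_n$ and $\E_n$ for probability and expectation with respect to $\phi$. For $\gamma\in\Gamma$, let $F_n(\gamma)$ and $C_{n,d}(\gamma)$ count the fixed points and the $d$-cycles of $\phi(\gamma)$. We write $[\sigma]$ for the conjugacy class, or cycle type, of a permutation $\sigma$.

Call $\gamma\neq1$ \emph{primitive} if it is not a proper power, and let $\mathcal P_0$ be the set of primitive elements up to conjugation and inversion. Its members correspond to the primitive unoriented closed geodesics of $X$. The $d$-cycles of $\phi(\gamma)$ correspond to the primitive closed geodesics of the cover that lie over $\gamma$ with degree $d$. So the way in which several geodesics split in a random cover is the subject of the following question.

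\begin{question}\label{q}
Given distinct $\gamma_1,\dots,\gamma_t\in\mathcal P_0$, what is the joint law of the cycle types $[\phi(\gamma_1)],\dots,[\phi(\gamma_t)]$ when $n$ is large?
\end{question}

Every non-trivial element is a power of a primitive one, so an answer covers all finite tuples in $\Gamma$.

There is one visible obstruction to independence, namely that $\sgn\circ\,\phi$ factors through $H_1(\Gamma;\Z/2)$. Put
\begin{align*}
R&=\Big\{I\subseteq\{1,\dots,t\}:\ \sum_{i\in I}\gamma_i=0\text{ in }H_1(\Gamma;\Z/2)\Big\},\\
H_n&=\Big\{(\sigma_1,\dots,\sigma_t)\in S_n^t:\ \prod_{i\in I}\sgn(\sigma_i)=1\text{ for all }I\in R\Big\}.
\end{align*}
Then $(\phi(\gamma_1),\dots,\phi(\gamma_t))$ always lies in $H_n$, a subgroup of index $|R|$ in $S_n^t$. We show that asymptotically there is no other obstruction.

\subsection{Recent Progress}
For orientable $X$, Magee and Puder \cite{MP} proved that if $\gamma$ is primitive and $a$ is fixed, then $\E_n[F_n(\gamma^a)]$ tends to the number of divisors of $a$. Puder and Zimhoni \cite{PZ} obtained Poisson limits for the variables $C_{n,d}(\gamma)$, and the asymptotic independence of two fixed point counts. The closest predecessor of this paper is the following theorem of Maoz. Throughout, the $Z^{(i)}_{1/d}$ are independent Poisson variables with means $1/d$.

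\begin{thm}[Theorems 1.8 and 1.11 in \cite{Maoz}]\label{maoz}
Let $X$ be orientable, let $\gamma_1,\dots,\gamma_t\in\mathcal P_0$ be distinct, and fix positive integers $a_{i,1},\dots,a_{i,r_i}$ for each $i$. Then
\[
\E_n\Big[\prod_{i=1}^t\prod_{j=1}^{r_i}F_n(\gamma_i^{a_{i,j}})\Big]
=\prod_{i=1}^t\E_n\Big[\prod_{j=1}^{r_i}F_n(\gamma_i^{a_{i,j}})\Big]+O(1/n),
\]
where the constant depends on the $\gamma_i$ and the $a_{i,j}$. Moreover, for fixed $b$, the array $(C_{n,d}(\gamma_i))_{i\le t,d\le b}$ converges in distribution to $(Z^{(i)}_{1/d})_{i\le t,d\le b}$.
\end{thm}

Estimates for $\E_n[F_n(\gamma)]$ that are uniform in $\gamma$ were given by Magee, Naud and Puder \cite{MNP} for word length $O(\log n)$, and by Magee, Puder and van Handel \cite{MPvH} for word length up to a small power of $n$. Applied to the powers of one element, the latter concern cycles of length up to a small power of $n$. Cassidy \cite{Ca2} recently gave another approach to the results of \cite{MP}, and raised the problem of treating other characters of $S_n$.

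For free groups the short cycles were determined by Nica \cite{Nica}. Much finer estimates are now known for the expectations of stable characters, whose Young diagrams have few boxes outside the first row \cite{PP,HP,Ca1,TS}. These characters do not detect cycles of length comparable to $n$. Convergence in total variation is known for words of special shapes, such as the commutator \cite{GS} and products of two words in disjoint letters \cite{LST}. As far as we know, the law of the long cycles of a general element had not been determined, either in surface groups or in free groups.

\subsection{Main Results}
From now on, \emph{$\Gamma$ is the fundamental group of a closed connected hyperbolic surface, orientable or not, or a free group of finite rank at least two}, and $\gamma_1,\dots,\gamma_t\in\mathcal P_0$ are distinct. The definitions above make sense in all these cases. Constants may depend on $\Gamma$ and on the $\gamma_i$, and $n$ is taken to be large. Our main theorem answers Question~\ref{q}.

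\begin{thm}\label{main}
Let $(\sigma_1,\dots,\sigma_t)$ be uniformly distributed in $H_n$. Then
\[
\dtv\Big(\big([\phi(\gamma_1)],\dots,[\phi(\gamma_t)]\big),\ \big([\sigma_1],\dots,[\sigma_t]\big)\Big)=O(1/n).
\]
The rate is optimal: on an orientable surface of any genus $g\geq2$, the distance has order exactly $1/n$ for $t=1$ and $\gamma_1=[a_1,b_1]$.
\end{thm}

The first corollary gives the full range of the Poisson approximation in Theorem~\ref{maoz}, and describes the cycles beyond that range.

\begin{cor}\label{cycles}
\leavevmode
\begin{enumerate}
\item Uniformly in $1\le b\le n$,
\[
\dtv\Big(\big(C_{n,d}(\gamma_i)\big)_{i\le t,d\le b},\ \big(Z^{(i)}_{1/d}\big)_{i\le t,d\le b}\Big)=O(b/n).
\]
This distance tends to zero if and only if $b=o(n)$.
\item For each $i$, list the cycle lengths of $\phi(\gamma_i)$ in decreasing order and divide them by $n$. These $t$ sequences converge jointly in distribution to independent Poisson--Dirichlet sequences with parameter $1$.
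\end{enumerate}
\end{cor}

Total variation does not control moments. The next theorem is the moment statement of Theorem~\ref{maoz}, made uniform in the exponents.

\begin{thm}\label{moments}
Fix $r_1,\dots,r_t\geq1$. For arbitrary positive integers $a_{i,j}$, put $f_i(\sigma)=\prod_{j=1}^{r_i}\fix(\sigma^{a_{i,j}})$, and let $M_i$ be the mean of $f_i$ on $S_n$. Then
\begin{equation}\label{mom1}
\E_n\Big[\prod_{i=1}^t\prod_{j=1}^{r_i}F_n(\gamma_i^{a_{i,j}})\Big]
=\frac1{|H_n|}\sum_{\bs\in H_n}\prod_{i=1}^tf_i(\sigma_i)+O\Big(\frac{M_1\cdots M_t}{n}\Big).
\end{equation}
If $\sum_ja_{i,j}\le n-2$ for every $i$, then the main term equals $M_1\cdots M_t$, and
\begin{equation}\label{mom2}
\E_n\Big[\prod_{i=1}^t\prod_{j=1}^{r_i}F_n(\gamma_i^{a_{i,j}})\Big]
=\big(1+O(1/n)\big)\prod_{i=1}^t\E_n\Big[\prod_{j=1}^{r_i}F_n(\gamma_i^{a_{i,j}})\Big].
\end{equation}
The constants depend on the $r_i$ but not on the $a_{i,j}$. In general \eqref{mom2} is false if $n-2$ is replaced by $n-1$.
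\end{thm}

We can also estimate the probability of a single tuple of cycle types.

\begin{thm}\label{local}
There are $A,\delta_0>0$ with the following property. If $\bs\in H_n$ and each $\sigma_i$ has at most $K\le n^{\delta_0}$ cycles, then
\[
\Prob_n\big(\phi(\gamma_i)\in[\sigma_i]\text{ for all }i\big)
=\frac{\#[\sigma_1]\cdots\#[\sigma_t]}{|H_n|}\Big(1+O\Big(\frac{K^A}{n}\Big)\Big).
\]
\end{thm}

For example, take $t=K=1$ and a primitive closed geodesic that is non-zero in $H_1(X;\Z/2)$. Its preimage in a random $n$-cover is a single closed geodesic with probability $1/n+O(1/n^2)$.

We do not treat elements $\gamma_i$ that vary with $n$. Some dependence of the constants on them is unavoidable, since the primitive element $a_1^{n!}a_2^{n!}$ lies in the kernel of every $\phi\in\Hom(\Gamma,S_n)$.

\subsection{Word Measures}
In a free group we can find the leading term of the distance. The \emph{primitivity rank} $\pi(w)$ of a word $w$ is the least rank of a subgroup that contains $w$ but has no basis containing $w$. The finite set of such subgroups of rank $\pi(w)$ is denoted $\Crit(w)$; see \cite{PP}. If there is no such subgroup, then $w$ belongs to a basis of the free group, and we read $n^{-\pi(w)}$ as zero.

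\begin{cor}\label{words}
Let $w\neq1$ be a word that is not a proper power.
\begin{enumerate}
\item Evaluate $w$ at independent uniform elements of $S_n$. Let $U_n$ be the uniform measure on $A_n$ if all exponent sums of $w$ are even, and on $S_n$ otherwise. The total variation distance from the resulting permutation to $U_n$ is
\[
\frac{|\Crit(w)|}{\mathrm e}\,n^{1-\pi(w)}+O\big(n^{-\pi(w)}\big),\qquad \mathrm e=2.718\ldots
\]
\item Evaluated at independent uniform elements of $A_n$, the word $w$ is within total variation distance $O(1/n)$ of the uniform measure on $A_n$.
\end{enumerate}
\end{cor}

In the terminology of \cite{LST}, part (2) says that every non-power word is almost uniform on the alternating groups.

\subsection{Overview of the Paper}
Section~\ref{bk} collects the facts about characters that we use. A typical permutation has few cycles, so only characters whose Young diagrams have a short diagonal can be non-zero on it. Lemma~\ref{key} bounds the expectations of all these characters at once. Assuming that lemma, we prove Theorem~\ref{main} and its corollaries in Section~\ref{mainsec}, and Theorems~\ref{moments} and~\ref{local} in Section~\ref{othersec}.

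Section~\ref{keysec} proves the lemma. In place of the subcovers and resolutions of \cite{MP,PZ,Maoz}, we cut the surface along the geodesics themselves and apply the Gauss--Bonnet formula to the resulting polygons.

\section{Background}\label{bk}

\subsection{Characters of \texorpdfstring{$S_n$}{Sn}}
A plain $\E$, the inner product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_q$ refer to the uniform probability measure on $S_n$ or on a power of $S_n$. For a partition $\lambda\vdash n$, let $V_\lambda$ be the irreducible representation, $\chi_\lambda$ its character and $d_\lambda$ its dimension. We realize $V_\lambda$ by real orthogonal matrices. The transposed partition $\lambda'$ satisfies $\chi_{\lambda'}=\sgn\cdot\chi_\lambda$. For the Murnaghan--Nakayama rule and the Jacobi--Trudi formula, see \cite[Chapter I]{Mac}.

The \emph{Durfee size} $u(\lambda)$ is the number of boxes on the diagonal of $\lambda$. The \emph{depth} is $k(\lambda)=n-\max(\lambda_1,\lambda'_1)$, so $u(\lambda)\le k(\lambda)+1$. Writing $\mu[n]=(n-|\mu|,\mu)$, a partition of depth $k$ has the form $\mu[n]$ or $\mu[n]'$ with $|\mu|=k$.

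Let $\cyc(\sigma)$ be the number of cycles of $\sigma$. For every integer $Q\geq1$,
\begin{equation}\label{cycgen}
\E\big[Q^{\cyc}\big]=\binom{n+Q-1}{n}\le(n+1)^{Q-1}.
\end{equation}

\begin{thm}[Theorem 1.1 in \cite{LS}]\label{zeta}
For fixed $s>0$, the sum $\zeta_n(s)=\sum_{\lambda\vdash n}d_\lambda^{-s}$ tends to $2$ as $n\to\infty$.
\end{thm}

The next two lemmas are of a standard kind; compare \cite{LS,LaS,Te}.

\begin{lem}\label{dim}
If $m$ is an integer with $0\le m\le\min(k(\lambda),n^{1/4})$, then $d_\lambda\geq n^{m/4}$. In particular, for fixed $B$ and large $n$, the inequality $d_\lambda\le n^B$ implies $k(\lambda)\le4B$.
\end{lem}

\begin{proof}
We may assume $m\geq1$ and $\lambda_1\geq\lambda_1'$, so that $\lambda_1\geq\sqrt n$. Let $\nu\subseteq\lambda$ be a diagram consisting of the first row and $m$ further boxes. Put $1,\dots,m$ at the start of its first row. Any $m$ of the remaining $\lambda_1$ numbers can then fill the lower rows of a standard tableau of shape $\nu$. Hence $d_\lambda\geq d_\nu\geq\binom{\lambda_1}{m}\geq(\lambda_1/m)^m\geq n^{m/4}$. For the last assertion use $m=\lfloor4B\rfloor+1$.
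\end{proof}

\begin{lem}\label{char}
Let $k=k(\lambda)$, and let $\sigma\in S_n$ have $K$ cycles.
\begin{enumerate}
\item If $u(\lambda)>K$, then $\chi_\lambda(\sigma)=0$.
\item $|\chi_\lambda(\sigma)|\le(2u(\lambda))^K$.
\item $|\chi_\lambda(\sigma)|\le(2K)^{3\min(k,K)}$.
\item $\|\chi_\lambda\|_q\le(kq)^k$ for every even $q\geq2$, where $0^0=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The Murnaghan--Nakayama rule expresses $\chi_\lambda(\sigma)$ as a signed count of the ways to empty $\lambda$ by removing $K$ rim hooks of prescribed lengths. A rim hook has at most one diagonal box, which gives (1). The removable rim hooks of length $\ell$ correspond to the boxes of hook length $\ell$. Each row and each column has at most one such box, and the first $u(\lambda)$ rows and $u(\lambda)$ columns cover $\lambda$ and its subdiagrams. So there are at most $2u(\lambda)$ choices at each step, which gives (2).

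When $k\geq K$, part (3) follows from (1) and (2). For the rest of the proof we may transpose and assume $\lambda_1=n-k$. Suppose $k<K$. The Jacobi--Trudi formula writes $\chi_\lambda$ as a signed sum of at most $(k+1)!$ permutation characters. Each counts the invariant colorings of $\{1,\dots,n\}$ by $k+1$ colors with prescribed class sizes, the first class having size at least $n-k$. Such a coloring is constant on cycles, and at most $k$ cycles avoid the first color. Therefore $|\chi_\lambda(\sigma)|\le(k+1)!\,(1+kK)^k\le K^{3k}$.

Finally, $V_\lambda$ is a summand of $(\mathbb R^n)^{\otimes k}$. So $\|\chi_\lambda\|_q^q=\dim(V_\lambda^{\otimes q})^{S_n}$ is at most the number of orbits of $S_n$ on $\{1,\dots,n\}^{kq}$, which is at most $(kq)^{kq}$.
\end{proof}

The following is the rationality argument of \cite{Nica,LP}, with signs added.

\begin{lem}\label{rational}
Let $x_1,\dots,x_r$ be independent and uniform in $S_n$. Fix words $w_1,\dots,w_m$, partitions $\mu^1,\dots,\mu^m$ and a set $S\subseteq\{1,\dots,r\}$. For large $n$,
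\[
\E\Big[\prod_{e\in S}\sgn(x_e)\prod_{j=1}^m\chi_{\mu^j[n]}\big(w_j(x_1,\dots,x_r)\big)\Big]
\]
is a rational function of $n$, and it is zero if $S\neq\emptyset$.
\end{lem}

\begin{proof}
For large $n$, the character $\chi_{\mu[n]}(\sigma)$ is a polynomial in $\fix(\sigma),\fix(\sigma^2),\dots$ that does not depend on $n$ \cite[Appendix B]{HP}. (In particular, $d_{\mu[n]}$ is a polynomial in $n$.) So it suffices to treat a product of fixed point counts of words in place of the product of characters.

Draw each word as a cycle with directed edges labeled by its letters. The product counts the maps from the vertices of these cycles to $\{1,\dots,n\}$ that are compatible with $x_1,\dots,x_r$. Sort all maps by their partition into fibers. A partition with $b$ blocks accounts for $(n)_b=n(n-1)\cdots(n-b+1)$ maps. Either none of these can be compatible, or each prescribes exactly $m_e$ values of $x_e$, where $m_e$ depends only on the partition. In the second case each is compatible with probability $\prod_e1/(n)_{m_e}$. Given this event, the signs of the $x_e$ are independent and unbiased once $n\geq\max_em_e+2$.
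\end{proof}

\subsection{Fourier Coefficients of the Joint Law}
For a tuple $\bl=(\lambda^1,\dots,\lambda^t)$ of partitions of $n$, put
\[
\chi_\bl(\bs)=\prod_i\chi_{\lambda^i}(\sigma_i),\qquad
D(\bl)=\prod_id_{\lambda^i},\qquad
W(\bl)=\E_n\Big[\prod_i\chi_{\lambda^i}(\phi(\gamma_i))\Big].
\]
The two laws in Theorem~\ref{main} are described by the following probability densities on $S_n^t$:
\begin{align*}
p(\bs)&=\frac{(n!)^t}{\#[\sigma_1]\cdots\#[\sigma_t]}\,\Prob_n\big(\phi(\gamma_i)\in[\sigma_i]\text{ for all }i\big),\\
p_0(\bs)&=|R|\,\mathbf 1_{H_n}(\bs)=\sum_{I\in R}\prod_{i\in I}\sgn(\sigma_i).
\end{align*}
The distance between the laws is $\dtv=\E[(p_0-p)_+]$.

Set $W_0(\bl)=1$ if $\chi_\bl(\bs)=\prod_{i\in I}\sgn(\sigma_i)$ for some $I\in R$, and $W_0(\bl)=0$ otherwise. Note that $W_0(\bl)=1$ implies $W(\bl)=1$. By orthogonality of characters,
\begin{equation}\label{fourier}
p-p_0=\sum_\bl\big(W(\bl)-W_0(\bl)\big)\chi_\bl .
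\end{equation}

\section{The Proof of Theorem \ref{main} and its Corollaries}\label{mainsec}

\subsection{Proof of the Main Theorem \ref{main}}
All our results rest on the next lemma, which is proved in Section~\ref{keysec}.

\begin{lem}\label{key}
There are $c,\delta>0$ such that, if $\Lambda$ denotes the set of $\bl$ with $u(\lambda^i)\le n^\delta$ for all $i$, then
\begin{align}
\sum_{\bl\in\Lambda}|W(\bl)-W_0(\bl)|\,D(\bl)^c&=O(1),\label{key1}\\
\sum_{\bl\in\Lambda}|W(\bl)-W_0(\bl)|&=O(1/n).\label{key2}
\end{align}
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $B\geq1$, and let $P_B$ be the part of the sum \eqref{fourier} with $D(\bl)\le n^{B/c}$. By Lemma~\ref{dim}, the partitions occurring in it have bounded depth. So it has boundedly many terms, all indexed by members of $\Lambda$. We claim that
\begin{equation}\label{trunc}
\dtv=\tfrac12\|P_B\|_1+O_B(n^{-B}).
\end{equation}

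Let $\Omega\subseteq S_n^t$ be the set where every $\sigma_i$ has at most $n^\delta$ cycles. By \eqref{cycgen} with $Q=2$, its complement has measure at most $t(n+1)2^{-n^\delta}$. Everywhere we have $(p_0-p)_+\le2^t$, and $|P_B|=O(n^{B/c})$ by \eqref{key2}. Hence the complement of $\Omega$ contributes $O_B(n^{-B})$ to both $\E[(p_0-p)_+]$ and $\E[(-P_B)_+]$.

On $\Omega$, the characters indexed outside $\Lambda$ vanish, by Lemma~\ref{char}(1). Since $\|\chi_\bl\|_1\le1$, the bound \eqref{key1} gives
\[
\E\big[|p-p_0-P_B|\,\mathbf 1_\Omega\big]\le\sum_{\bl\in\Lambda,\ D(\bl)>n^{B/c}}|W(\bl)-W_0(\bl)|=O(n^{-B}).
\]
Thus $\dtv=\E[(-P_B)_+]+O_B(n^{-B})$. This is \eqref{trunc}, because $P_B$ has mean zero. Taking $B=1$ and using \eqref{key2}, we get $\dtv=O(1/n)$.

For optimality let $\gamma_1=[a_1,b_1]$. It is primitive, being represented by an essential simple closed curve on an orientable surface. By Frobenius' formula, a product of $h$ independent commutators has density $\sum_\lambda d_\lambda^{1-2h}\chi_\lambda$. Therefore
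\[
p=\frac1{\zeta_n(2g-2)}\Big(\sum_\lambda d_\lambda^{-1}\chi_\lambda\Big)\Big(\sum_\mu d_\mu^{3-2g}\chi_\mu\Big).
\]
Each product $\chi_\lambda\chi_\mu$ is a non-negative combination of irreducible characters. The term $\lambda=(n-1,1)$, $\mu=(n)$ therefore shows that $\|P_2\|_2\geq W((n-1,1))\geq1/(3n)$.

By Lemma~\ref{char}(4), the boundedly many characters in $P_2$ have bounded $L^4$ norms, so $\|P_2\|_4=O(\|P_2\|_2)$. H\"older's inequality $\|P_2\|_2^3\le\|P_2\|_1\|P_2\|_4^2$ then gives $\|P_2\|_2=O(\|P_2\|_1)$. Now \eqref{trunc} with $B=2$ bounds $\dtv$ below by a positive multiple of $1/n$.
\end{proof}

\subsection{Proof of Corollary \ref{cycles}}
We use two classical facts about a uniform element of $S_n$. Its numbers of cycles of lengths $1,\dots,b$ are within total variation distance $O(b/n)$ of independent Poisson variables with means $1,\dots,1/b$ \cite{AT}. Its cycle lengths, ordered by least elements and divided by $n$, converge to the uniform stick-breaking sequence, and this implies that the ranked lengths converge to the Poisson--Dirichlet law \cite{ABT}.

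\begin{proof}[Proof of Corollary \ref{cycles}]
By Theorem~\ref{main} we may work with a uniform $\bs\in H_n$. Given their signs, the $\sigma_i$ are independent and uniform on cosets of $A_n$. So it is enough to check that the two facts hold on each coset.

If $\sigma$ is uniform on one coset, then $\sigma\cdot(1\,2)$ is uniform on the other. The two have the same cycles of length at most $b$, unless $1$ or $2$ lies on such a cycle in one of them. On a coset, a given point lies on such a cycle with probability at most $2b/n$. So the two laws of the short cycle counts are within $8b/n$ of each other, and hence of their average. This proves the bound in (1).

Conversely, suppose that $b\geq\varepsilon n$ along a subsequence. The variable $\sum_{b/2<d\le b}Z^{(1)}_{1/d}$ is Poisson with mean at least $1/2$, so it exceeds $2/\varepsilon$ with probability bounded away from zero. The corresponding number of cycles never exceeds $2/\varepsilon$.

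For (2), fix $m$ and reveal the first $m$ cycles of a uniform element of $S_n$, in order of least elements. With probability tending to one at least two points remain, and then the sign is conditionally unbiased. So these $m$ normalized lengths have the same limit law on each coset as on $S_n$.
\end{proof}

\subsection{Proof of Corollary \ref{words}}
Here $\Gamma$ is free, $t=1$ and $\gamma_1=w$. We need the following estimates of Puder--Parzanchevski \cite[Theorem 1.8]{PP} and Hanany--Puder \cite[Corollary 1.7]{HP}. For a non-power $w$ and each fixed $\mu$ with $|\mu|\geq2$,
\begin{equation}\label{hp}
W((n-1,1))=|\Crit(w)|\,n^{1-\pi(w)}+O(n^{-\pi(w)}),\qquad W(\mu[n])=O(n^{-\pi(w)}).
\end{equation}

\begin{proof}[Proof of Corollary \ref{words}]
A word that belongs to a basis is exactly uniform on every finite group, so assume $\pi(w)<\infty$. The laws in question are invariant under conjugation by $S_n$, so their distances equal those of the corresponding cycle types.

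For (1), note that $U_n$ is the uniform measure on $H_n$, and apply \eqref{trunc} with $B=\pi(w)$. If all exponent sums are even, then $p_0=1+\sgn$ and $W(\mu[n]')=W(\mu[n])$. Otherwise $p_0=1$, and $W(\mu[n]')=0$ by Lemma~\ref{rational}. In both cases \eqref{hp} gives
\[
\big\|P_B-|\Crit(w)|\,n^{1-\pi(w)}(\fix-1)\,p_0\big\|_1=O(n^{-\pi(w)}).
\]
The function $\fix$ has mean $1$ on $H_n$, so $\frac12\|(\fix-1)p_0\|_1$ is the proportion of derangements in $H_n$. This proportion is $1/\mathrm e+O(1/n)$, by the case $b=1$ of the previous proof.

For (2), apply Theorem~\ref{main} to $w$ together with the $r$ free generators; these are distinct members of $\mathcal P_0$. In both laws, condition on the $r$ permutations attached to the generators being even. This event has probability $2^{-r}$, so the distance remains $O(1/n)$. In the conditioned uniform law on $H_n$, the coordinate attached to $w$ is uniform on $A_n$.
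\end{proof}

\section{Proving Theorems \ref{moments} and \ref{local}}\label{othersec}

\subsection{Proof of Theorem \ref{moments}}
A product of boundedly many cycle counts involves only characters of bounded Durfee size, however long the cycles are. For a single cycle count, the explicit expansion is due to Alon and Kozma \cite{AK}.

\begin{proof}[Proof of Theorem \ref{moments}]
Let $\ell=(\ell_1,\dots,\ell_m)$ be positive integers with sum $|\ell|\le n$. Let $N_\ell(\sigma)$ count the tuples $(y_1,\dots,y_m)$ of points on distinct cycles of $\sigma$, with $y_j$ on an $\ell_j$-cycle. To specify $\sigma$ together with such a tuple is to specify a list of $|\ell|$ distinct points and a permutation of the other points. So for every class function $h$,
\[
\langle N_\ell,h\rangle=\E_\tau\big[h(c_1\cdots c_m\tau)\big],
\]
where the $c_j$ are fixed disjoint cycles of lengths $\ell_j$, and $\tau$ is a uniform permutation of the remaining points.

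It follows that $\E[N_\ell]=1$, and that $\langle N_\ell,\sgn\rangle=0$ when $|\ell|\le n-2$. By the Murnaghan--Nakayama rule, $\langle N_\ell,\chi_\lambda\rangle$ is a signed count of the ways to remove rim hooks of lengths $\ell_1,\dots,\ell_m$ from $\lambda$ and leave at most one row. As in Lemma~\ref{char}, it vanishes unless $u(\lambda)\le m+1$, and its absolute value is at most $(2m+2)^m$.

The number $f_i(\sigma)$ counts the $r_i$-tuples of points whose $j$-th member lies on a cycle of length dividing $a_{i,j}$. Sort these tuples according to which members share a cycle and to the lengths of the cycles used. If there are $m$ such cycles, of lengths $\ell_1,\dots,\ell_m$ and carrying $s_1,\dots,s_m$ members, the count is $\ell_1^{s_1-1}\cdots\ell_m^{s_m-1}N_\ell(\sigma)$. Thus $f_i$ is a non-negative combination of functions $N_\ell$ with $m\le r_i$ and $|\ell|\le\min(n,\sum_ja_{i,j})$. Its coefficients add up to $M_i$, since $\E[N_\ell]=1$. Consequently
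\[
|\langle f_i,\chi_\lambda\rangle|\le(2r_i+2)^{r_i}M_i,
\]
and $\langle f_i,\chi_\lambda\rangle=0$ when $u(\lambda)>r_i+1$. The left side of \eqref{mom1} minus the main term is therefore
\[
\sum_{\bl\in\Lambda}\big(W(\bl)-W_0(\bl)\big)\prod_i\langle f_i,\chi_{\lambda^i}\rangle=O(M_1\cdots M_t/n),
\]
by \eqref{key2}. This proves \eqref{mom1}.

The main term equals
\begin{equation}\label{mainterm}
\sum_{I\in R}\ \prod_{i\in I}\langle f_i,\sgn\rangle\prod_{i\notin I}M_i .
\end{equation}
If $\sum_ja_{i,j}\le n-2$ for all $i$, only $I=\emptyset$ contributes, so the left side of \eqref{mom2} is $M_1\cdots M_t(1+O(1/n))$. The same statement for the single element $\gamma_i$ shows that the $i$-th factor on the right is $M_i(1+O(1/n))$. This proves \eqref{mom2}.

For the last assertion, take $\gamma_1=a_1$ and $\gamma_2=a_1b_1^2$ in an orientable surface group. Their integral homology classes show that they are distinct members of $\mathcal P_0$, and $R=\{\emptyset,\{1,2\}\}$. Let $n-1$ be an odd prime, $r_1=r_2=1$ and $a_{1,1}=a_{2,1}=n-1$. Then $f_i=N_{(1)}+N_{(n-1)}$, so $M_i=2$ and $\langle f_i,\sgn\rangle=1$. By \eqref{mom1} and \eqref{mainterm}, the expectation of the product tends to $5$, while the product of the expectations tends to $4$.
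\end{proof}

\subsection{Proof of Theorem \ref{local}}
\begin{proof}
Fix $0<\delta_0<\min(\delta,1/4,c/12)$ and put $s=12\log(2K)/\log n$, so that $0<s<c$ for large $n$. Given $\lambda$, let $m=\min(k(\lambda),K)$. Lemmas~\ref{char}(3) and~\ref{dim} give
\[
|\chi_\lambda(\sigma_i)|\le(2K)^{3m}=n^{sm/4}\le d_\lambda^{\,s}.
\]
By Lemma~\ref{char}(1), only $\bl\in\Lambda$ contribute to \eqref{fourier} at $\bs$. Interpolating between \eqref{key1} and \eqref{key2} by H\"older's inequality, we obtain
\[
|p(\bs)-p_0(\bs)|\le\sum_{\bl\in\Lambda}|W(\bl)-W_0(\bl)|\,D(\bl)^s=O\big(n^{-1+s/c}\big)=O\big((2K)^{12/c}/n\big).
\]
Since $p_0(\bs)=|R|=(n!)^t/|H_n|$, the theorem follows with $A=12/c$.
\end{proof}

\section{Proving Lemma \ref{key}}\label{keysec}

\subsection{Outline of the Proof}
There are three steps.
\begin{enumerate}
\item We cut the surface into convex polygons along closed geodesics that include the $\gamma_i$. Then $W(\bl)$ becomes a sum over labelings of the polygons by partitions. A polygon labeled $\alpha$ contributes a factor $d_\alpha$, and each crossing contributes a contraction of invariant tensors.
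\item We bound the contraction at a crossing in terms of the angles there. By Gauss--Bonnet, the corners of a polygon more than compensate for its factor $d_\alpha$. Part of the surplus is exchanged for a negative power of $D(\bl)$.
\item The number of choices of the tensors is a product of Kronecker coefficients. We show that it is negligible when $\bl\in\Lambda$, and sum over the labelings.
\end{enumerate}

The expansion in step 1 is the spin network formula of two-dimensional gauge theory. See Witten \cite{Wi}, and L\'evy \cite{Le} and Dahlqvist \cite{Da} for recent applications to unitary groups. At a double point, the bounds that we average in step 2 are the familiar unitarity bounds for a $6j$-symbol. The main new idea is to average them with the hyperbolic angles as weights.

In step 3 we bound Kronecker coefficients through $L^q$ norms of characters, as do Lifshitz and Marmor \cite{LM}. Bounds in terms of Durfee sizes appear in \cite{PaP,Te}. We need a version in which only one of the three partitions is restricted.

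\subsection{Additional Background}

\subsubsection{Background for step 1}
We write $\Gamma=\pi_1(Y)$, where $Y$ is a subsurface of a closed hyperbolic surface $X$. For a surface group take $Y=X$. For the free group of rank $r$, let $Y$ be a hyperbolic sphere with $r+1$ holes and geodesic boundary, and let $X$ be its double. In either case the $\gamma_i$ are represented by distinct primitive unoriented closed geodesics in $Y$, which we also call $\gamma_i$.

\begin{lem}\label{fill}
The $\gamma_i$ and the components of $\partial Y$ belong to a finite family of distinct primitive closed geodesics of $X$ with the following properties. Every member is crossed transversally by some member. Every component of the complement of the family is an embedded copy of the interior of a compact convex hyperbolic polygon.
\end{lem}

\begin{proof}
Closed geodesics are dense in the unit tangent bundle of $X$. So each geodesic segment of length $1$ is crossed transversally, at an interior point, by a closed geodesic. This is an open condition on the initial vector of the segment, so by compactness finitely many closed geodesics serve for all segments. Add the given geodesics to these.

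The lifts of the family to the hyperbolic plane form a locally finite set of lines. The complementary components are convex and have diameter at most $1$, so they are interiors of compact convex polygons. Their stabilizers in $\pi_1(X)$ are finite, hence trivial.
\end{proof}

Fix such a family. It defines a cell structure on $X$ whose vertices are the crossing points, and $Y$ is a subcomplex. Let $\mathcal E$ and $\mathcal F$ be the sets of edges and faces. Each edge is traversed exactly once, by exactly one member of the family. This is where we use that the $\gamma_i$ are primitive and distinct.

We allow multiple crossings. If $m\geq2$ geodesic arcs pass through a vertex, it has $2m$ half-edges and $2m$ corners. The angles $\theta_1,\dots,\theta_{2m}$ of the corners, in cyclic order, satisfy
\begin{equation}\label{angles}
\theta_{j+m}=\theta_j,\qquad\theta_1+\dots+\theta_m=\pi .
\end{equation}
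For each face $f$, the Gauss--Bonnet formula gives
\begin{equation}\label{gb}
\sum_{\text{corners of }f}\frac{\pi-\theta}{2\pi}=1+\frac{\Area(f)}{2\pi}\geq1+\omega,
\qquad\text{where }\omega=\min_{f\in\mathcal F}\frac{\Area(f)}{2\pi}>0 .
\end{equation}

We will also need the normalization
\[
\mathcal Z_n=(n!)^{\chi(Y)-1}\,\#\Hom(\Gamma,S_n),
\]
where $\chi(Y)$ is the Euler characteristic. For a free group $\mathcal Z_n=1$. For a closed surface, the classical formula for the number of homomorphisms \cite[Proposition 3.2]{LS} gives $\mathcal Z_n=\zeta_n(-\chi(X))$; in the non-orientable case this uses that every $V_\lambda$ is real. In all cases $\mathcal Z_n\geq1$.

\subsubsection{Background for step 2}
Tensor products of real inner product spaces carry their Euclidean norms. For $\xi\in U\otimes V$ and $\xi'\in V\otimes U'$, let $\xi\xi'\in U\otimes U'$ be the contraction along $V$. If tensors are viewed as matrices, this is the matrix product.

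\begin{lem}\label{contract}
We have $\|\xi\xi'\|\le\|\xi\|\|\xi'\|$. Suppose in addition that $U,V,U'$ are orthogonal representations of $S_n$, that $V$ is irreducible of dimension $d$, and that $\xi$ and $\xi'$ are invariant. Then $\xi\xi'$ is invariant and $\|\xi\xi'\|=d^{-1/2}\|\xi\|\|\xi'\|$.
\end{lem}

\begin{proof}
The first claim follows from Cauchy--Schwarz. In the second, $\xi\colon V\to U$ and $\xi'\colon U'\to V$ are intertwiners, and hence so is $\xi\xi'$. By Schur's lemma $\xi^{\mathsf T}\xi$ is a scalar, and taking traces shows that the scalar is $\|\xi\|^2/d$.
\end{proof}

\begin{prop}\label{vertex}
Let $m\geq2$ and read indices modulo $2m$. Let $U_j$ and $L_j=L_{j+m}$ be irreducible representations of $S_n$, and let
\[
\psi_j\in U_{j-1}\otimes L_j\otimes U_j\qquad(1\le j\le2m)
\]
be invariant unit vectors. Let $J$ be the number obtained by contracting $\psi_j$ with $\psi_{j+1}$ along $U_j$ for $1\le j\le2m$, and $\psi_j$ with $\psi_{j+m}$ along $L_j$ for $1\le j\le m$. Then for any positive numbers $\theta_j$ satisfying \eqref{angles},
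\begin{equation}\label{v1}
|J|\le\prod_{j=1}^{2m}(\dim U_j)^{-(\pi-\theta_j)/(2\pi)}.
\end{equation}
Moreover, for every $j$,
\begin{equation}\label{v2}
|J|\le(\dim L_j)^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
Fix $1\le l\le m$, and split the tensors into the two chains $\psi_{l+1},\dots,\psi_{l+m}$ and $\psi_{l+m+1},\dots,\psi_{l+2m}$. The contractions inside the chains are exactly those along the $U_j$ with $j\neq l,l+m$. Perform them one at a time. Each joins two invariant tensors along one irreducible factor, so by Lemma~\ref{contract} it contributes a factor $(\dim U_j)^{-1/2}$ to the norm. All the remaining contractions join one chain to the other. Hence $J$ is the inner product of the two resulting tensors, and
\[
|J|\le\prod_{j\neq l,\,l+m}(\dim U_j)^{-1/2}.
\]
Take the geometric mean of these $m$ bounds with weights $\theta_l/\pi$, which add up to $1$. The exponent of $\dim U_j$ becomes $-\frac12(1-\theta_j/\pi)$, which proves \eqref{v1}.

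For \eqref{v2}, first contract $\psi_j$ with $\psi_{j+m}$ along $L_j$. This is the only contraction between them, since $m\geq2$, and it gives a tensor of norm $(\dim L_j)^{-1/2}$. Then absorb the other tensors one at a time, contracting along all shared factors. By the first claim of Lemma~\ref{contract}, the norm never increases.
\end{proof}

\subsubsection{Background for step 3}
The Kronecker coefficient of $\lambda,\alpha,\beta\vdash n$ is
\[
\kappa(\lambda,\alpha,\beta)=\dim(V_\lambda\otimes V_\alpha\otimes V_\beta)^{S_n}=\E[\chi_\lambda\chi_\alpha\chi_\beta].
\]

\begin{prop}\label{kron}
For every $0<\varepsilon\le1$ there are $\delta>0$ and $n_0$ such that, for all $n\geq n_0$ and all $\lambda,\alpha,\beta\vdash n$ with $u(\lambda)\le n^\delta$,
\[
\kappa(\lambda,\alpha,\beta)\le(d_\lambda d_\alpha)^\varepsilon .
\]
\end{prop}

\begin{proof}
Fix an even $q\geq4$ with $2/q\le\varepsilon$, and define $q'$ by $1/q+1/q'=1/2$. From $\|\chi_\alpha\|_2=1$ and $\|\chi_\alpha\|_\infty=d_\alpha$ we get $\|\chi_\alpha\|_{q'}\le d_\alpha^{1-2/q'}=d_\alpha^{2/q}$. By H\"older's inequality,
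\[
\kappa(\lambda,\alpha,\beta)\le\|\chi_\lambda\|_q\|\chi_\alpha\|_{q'}\|\chi_\beta\|_2\le\|\chi_\lambda\|_q\,d_\alpha^{\,\varepsilon}.
\]
It remains to prove that $\|\chi_\lambda\|_q\le d_\lambda^{\,\varepsilon}$. Put $\delta=\varepsilon/(16q)$, $m=\lfloor n^{\varepsilon/8}\rfloor$ and $k=k(\lambda)$.

If $k\le m$, then $kq\le n^{\varepsilon/4}$ for large $n$. Lemmas~\ref{char}(4) and~\ref{dim} give
\[
\|\chi_\lambda\|_q\le(kq)^k\le n^{\varepsilon k/4}\le d_\lambda^{\,\varepsilon}.
\]

If $k>m$, put $Q=(2u(\lambda))^q\le2^qn^{\varepsilon/16}$. Lemma~\ref{char}(2) and \eqref{cycgen} give $\|\chi_\lambda\|_q^q\le\E[Q^{\cyc}]\le(n+1)^Q$, while Lemma~\ref{dim} gives $d_\lambda^{\,\varepsilon}\geq n^{\varepsilon m/4}$. Since $Q=o(m)$ uniformly in $\lambda$, the required inequality holds for large $n$.
\end{proof}

\subsection{The Proof}

\begin{proof}[Proof of Lemma \ref{key}]
\textbf{Step 1.} Orient the edges, and let $x=(x_e)_{e\in\mathcal E}$ be independent uniform elements of $S_n$. For a closed edge path $w$, let $x(w)$ be the product of the $x_e^{\pm1}$ along $w$. Its conjugacy class depends on neither the starting point nor the direction of $w$.

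Call $x$ \emph{flat} if $x(\partial f)=1$ for every face $f\subseteq Y$. A flat $x$ defines a homomorphism $\pi_1(Y)\to S_n$. Given the homomorphism, $x$ can be chosen freely on a spanning tree of the $1$-skeleton of $Y$ and on the edges outside $Y$, and is then determined. So, conditionally on flatness, the homomorphism is uniform. The same count shows that $x$ is flat with probability $\mathcal Z_n(n!)^{-\#\{f\subseteq Y\}}$.

By a \emph{labeling} $\alpha$ we mean a choice of $\alpha_f\vdash n$ for each $f\in\mathcal F$, with $\alpha_f=(n)$ for the faces outside $Y$. Put $D(\alpha)=\prod_fd_{\alpha_f}$. Applying the identity $n!\,\mathbf 1_{\sigma=1}=\sum_\nu d_\nu\chi_\nu(\sigma)$ to each face of $Y$, we obtain
\begin{equation}\label{state}
\mathcal Z_nW(\bl)=\sum_\alpha T(\bl,\alpha),
\end{equation}
where
\begin{equation}\label{T}
T(\bl,\alpha)=D(\alpha)\,\E\Big[\prod_{i=1}^t\chi_{\lambda^i}(x(\gamma_i))\prod_{f\in\mathcal F}\chi_{\alpha_f}(x(\partial f))\Big].
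\end{equation}

Label the geodesic $\gamma_i$ by $\lambda^i$, and the other members of the family by $(n)$. Three strands now run along each edge $e$: the geodesic containing $e$, with label $\lambda_e$, and the face boundaries on its two sides, with labels $\alpha_e^-$ and $\alpha_e^+$. (The two sides may belong to the same face.)

Expand each character in \eqref{T} as the trace of a product of matrices. There is one summation index for each corner, and one for each passage of a geodesic through a vertex. An orthogonal representation $\rho$ satisfies $\rho(x_e^{-1})_{ba}=\rho(x_e)_{ab}$. So, in whichever direction a strand traverses $e$, it contributes $\rho(x_e)_{ab}$, where $a$ and $b$ are its indices at the initial and terminal ends of $e$. In particular, no orientation of $X$ is needed.

Together, the three strands along $e$ contribute a matrix entry of $x_e$ acting on $V_{\alpha_e^-}\otimes V_{\lambda_e}\otimes V_{\alpha_e^+}$. The average of this matrix is the orthogonal projection onto the invariant vectors. It equals $\sum_{\psi\in\mathcal B_e}\psi\psi^{\mathsf T}$, where $\mathcal B_e$ is an orthonormal basis of the invariants and $\#\mathcal B_e=\kappa(\lambda_e,\alpha_e^-,\alpha_e^+)$. Each summand places one copy of $\psi$ at each end of $e$, and the sum over the indices then factors over the vertices:
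\begin{equation}\label{network}
T(\bl,\alpha)=D(\alpha)\sum_{(\psi_e)\in\prod_e\mathcal B_e}\ \prod_vJ_v .
\end{equation}
Here $J_v$ is the contraction of the tensors on the half-edges at $v$. Neighboring half-edges share the index of the corner between them, and opposite half-edges share the index of their geodesic. Thus $J_v$ has the form treated in Proposition~\ref{vertex}, with the $U_j$ given by the labels at the corners and the $L_j$ by the labels of the geodesics.

\smallskip
\textbf{Step 2.} Apply \eqref{v1} at every vertex, with the hyperbolic angles, and collect the factors face by face. By \eqref{gb},
\begin{equation}\label{b1}
\prod_v|J_v|\le D(\alpha)^{-1-\omega}.
\end{equation}
Next choose $i$ with $d_{\lambda^i}$ maximal. Apply \eqref{v2} at one vertex on $\gamma_i$, and use $|J_v|\le1$ at all other vertices. This gives
\begin{equation}\label{b2}
\prod_v|J_v|\le D(\bl)^{-1/(2t)}.
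\end{equation}
Put $\eta=\omega/(2+2\omega)$ and $c=\eta/(6t)$. Then $(1-\eta)(1+\omega)=1+\omega/2$ and $3c\le\omega/2$. The geometric mean of \eqref{b1} and \eqref{b2} with weights $1-\eta$ and $\eta$ yields
\begin{equation}\label{b3}
D(\alpha)\prod_v|J_v|\le D(\alpha)^{-\omega/2}D(\bl)^{-3c}\le\Delta^{-3c},
\qquad\text{where }\Delta=D(\bl)D(\alpha).
\end{equation}

\smallskip
\textbf{Step 3.} Let $\delta$ be given by Proposition~\ref{kron} for $\varepsilon=c/|\mathcal E|$. This choice defines $\Lambda$. If $\bl\in\Lambda$, then $\#\mathcal B_e\le\Delta^\varepsilon$ for every edge, so the sum in \eqref{network} has at most $\Delta^c$ terms. By \eqref{b3},
\begin{equation}\label{Tbound}
|T(\bl,\alpha)|\le\Delta^{-2c}\qquad\text{for all $\bl\in\Lambda$ and all labelings $\alpha$.}
\end{equation}
Theorem~\ref{zeta} gives
\begin{equation}\label{sum}
\sum_{\bl,\alpha}\Delta^{-c}\le\zeta_n(c)^{t+|\mathcal F|}=O(1).
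\end{equation}

The tuples with $W_0(\bl)=1$ contribute nothing to \eqref{key1} or \eqref{key2}. For the others, \eqref{state} and $\mathcal Z_n\geq1$ give
\[
|W(\bl)-W_0(\bl)|\le\sum_\alpha|T(\bl,\alpha)|.
\]
Since $D(\bl)\le\Delta$, the bound \eqref{key1} follows from \eqref{Tbound} and \eqref{sum}.

To prove \eqref{key2}, we divide the pairs $(\bl,\alpha)$ with $\bl\in\Lambda$ and $W_0(\bl)=0$ into three classes.

\emph{Pairs with $\Delta>n^{1/c}$.} Here $|T(\bl,\alpha)|\le n^{-1}\Delta^{-c}$. By \eqref{sum}, the total contribution is $O(1/n)$.

\emph{Pairs with $\Delta=1$.} Every label is the trivial or the sign representation. Let $I$ be the set of $i$ with $\chi_{\lambda^i}=\sgn$. Let $z$ be the cellular $1$-chain modulo $2$ formed by the $\gamma_i$ with $i\in I$ and the boundaries of the faces labeled by the sign. Then $T(\bl,\alpha)=\E[\prod_e\sgn(x_e)^{z_e}]$, which vanishes unless $z=0$. The faces labeled by the sign lie in $Y$, so $z=0$ would give $I\in R$, contrary to $W_0(\bl)=0$. These pairs contribute zero.

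\emph{Pairs with $1<\Delta\le n^{1/c}$.} By Lemma~\ref{dim}, each label has the form $\mu[n]$ or $\mu[n]'$ with $|\mu|\le4/c$, and at least one $\mu$ is non-empty. The number of ways to choose these partitions $\mu$, and to choose which labels are transposed, is bounded independently of $n$. Fix one choice and let $n$ vary. The factor $D(\alpha)$ is a polynomial in $n$. Each transposed label multiplies the integrand of \eqref{T} by a fixed product of signs of the $x_e$. So, by Lemma~\ref{rational}, $T(\bl,\alpha)$ is a rational function of $n$ for large $n$. By Lemma~\ref{dim} we have $\Delta\geq n^{1/4}$, so this function tends to zero by \eqref{Tbound}. A rational function that tends to zero is $O(1/n)$.

Adding the three contributions proves \eqref{key2}.
\end{proof}

\end{document}
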